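# Integrability or divergence of the Birkhoff normal form

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We decide Pérez-Marco's alternative for every non-resonant quadratic part: outside the classical convergent cases, the Birkhoff normal form diverges already for almost every cubic hamiltonian. At a real elliptic equilibrium we also identify the exceptions: a non-degenerate Birkhoff normal form converges if and only if the system is analytically integrable. No arithmetic condition is required.*

## Introduction

This article concerns hamiltonian systems
$$\dot x_i=\frac{\partial H}{\partial y_i},\qquad \dot y_i=-\frac{\partial H}{\partial x_i},\qquad i=1,\dots,n,$$
given by a convergent series $H=H_2+H_3+\cdots$ with real or complex coefficients. The eigenvalues $\pm\lambda_1,\dots,\pm\lambda_n$ at the origin are always assumed *non-resonant*: $k\cdot\lambda\ne0$ for $k\in\mathbf Z^n\setminus\{0\}$. In suitable complex symplectic coordinates $H_2=\lambda\cdot I$, where $I_i=x_iy_i$. A formal symplectic change of variables, the *normalization*, transforms $H$ into its *Birkhoff normal form*
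$$N(I)=\lambda\cdot I+\tfrac12AI\cdot I+\cdots .$$

We call $H$ *elliptic* if it is real in symplectic variables $(q,p)$ and $H_2=\sum\lambda_i(q_i^2+p_i^2)/2$. In that case we put $x=(q+ip)/\sqrt2$, $y=(q-ip)/\sqrt2$ and drop the constant factor that appears in the Poisson bracket. Then $\lambda$ and $N$ are real.

C.L. Siegel [Si] proved that the normalization is generically divergent. H. Eliasson asked what happens to $N$ itself. R. Pérez-Marco [PM] proved that, for fixed $H_2$, either $N$ always converges or it generically diverges, and left open which case occurs. X. Gong [Go] found divergent normal forms for some Liouville frequencies. Generic divergence for all non-resonant elliptic frequencies was proved by R. Krikorian [Kr] for symplectic maps and by B. Fayad [Fa] for flows with $n\ge2$.

The examples of Gong and Fayad use infinitely many monomials, adapted to a sequence of near resonances. They say nothing about polynomials of a given degree. Even after complexification, they require two of the $\lambda_i$ to have a real ratio. Our first theorem removes both restrictions.

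**Theorem 1.** *Let $H_2=\lambda\cdot I$ be non-resonant, and assume that $n\geq3$, or that $n=2$ and $\lambda_1/\lambda_2\in\mathbf R$. Then the Birkhoff normal form of $H_2+H_3$ diverges for all cubic forms $H_3$ outside a pluripolar set. In the real case it diverges for Lebesgue almost every real cubic form.*

*The same holds within the space of cubic forms in $x_1+y_1,\dots,x_n+y_n$. In the elliptic case these are the cubic potentials.*

In the remaining cases, $n=1$, or $n=2$ with $\lambda_1/\lambda_2\notin\mathbf R$, every analytic hamiltonian has a convergent normalization (J. Moser [Mo], A.D. Bruno [Br]). Thus the alternative of [PM] is decided for all quadratic parts, and divergence occurs in the lowest possible degree.

A deeper problem is to describe the exceptional hamiltonians, those whose normal form converges. We say that $N$ is *non-degenerate* if
$$v\in\mathbf R^n,\quad Av=0,\quad v\cdot\lambda=0\quad\Longrightarrow\quad v=0. \tag{ND}$$
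This condition on the 4-jet of $H$ follows from Kolmogorov's condition $\det A\ne0$, and also from the isoenergetic condition.

**Theorem 2.** *Let $H$ be real analytic, elliptic and non-resonant, with non-degenerate Birkhoff normal form $N$. If $N$ converges, then there is a germ of real analytic symplectic map $\Phi$, tangent to the identity, such that $H\circ\Phi=N$.*

Conversely, by a theorem of H. Ito [It], the existence of $n$ independent analytic first integrals in involution implies that some normalization converges, and hence that $N$ does. So among non-degenerate elliptic hamiltonians, the exceptional set of [PM] consists exactly of the integrable ones.

Krikorian asked whether a convergent non-degenerate normal form implies integrability when the frequencies are Diophantine ([Kr], §1.1). Theorem 2 answers this for equilibria of flows, in any dimension and without the Diophantine assumption. The closest earlier results are the following.

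- For area preserving twist maps, Krikorian [Kr] showed that convergence of the normal form forces the complement of the invariant circles to have unusually small measure.
- Bruno [Br] and H. Rüssmann [Ru] obtained a convergent normalization when $N$ is a function of $\lambda\cdot I$, under an arithmetic condition.
- R. de la Llave and M. Saprykina [L-S] obtained one near a torus of frequency zero, when $N$ is an analytic function of its non-degenerate quadratic part. They conjectured the analogue of Theorem 2 for invariant tori with $\det A\neq0$.

We do not treat maps or invariant tori. Theorem 2 is false at hyperbolic points, as we show at the end of the article.

Both proofs take place along the families of periodic orbits on which all the actions but one vanish. The transverse Taylor coefficients of $N$ are meromorphic along such a family, with possible poles at the resonant orbits. For Theorem 1 we exhibit poles that accumulate at the origin. For Theorem 2 we show that if $N$ has no poles, then the formal first integrals have no real poles. From this we obtain convergence, one degree of freedom at a time.

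Several ingredients come from earlier work. Reading divergence from second order terms, with an action variable in the denominators, follows [Go] and [Fa]. The link between first integrals and divisibility by the resonances is Poincaré's ([Po], ch. V). Newton schemes in which a formal solution guarantees that the linearized equation can be solved appear in [Ru], [Ll] and [L-S]. Other borrowings are indicated where they occur.

## 1) Normal forms and first integrals.

### a) Normal forms.

We write $z_i=(x_i,y_i)$, $\{F,G\}=\sum(F_{x_i}G_{y_i}-F_{y_i}G_{x_i})$, and for $k\in\mathbf Z^n$
$$|k|=\sum|k_i|,\qquad e_k=\prod x_i^{\max(k_i,0)}y_i^{\max(-k_i,0)},\qquad D_k=k\cdot\partial_I,\qquad g_k=D_kN.$$
Every series has a unique expansion $F=\sum F_k(I)e_k$ into *harmonics*. Its *mean* is $\langle F\rangle=F_0$. A direct computation gives
$$\{F,N\}=\sum_k g_kF_ke_k,\qquad \langle\{F,G\}\rangle=\sum_kD_k(F_kG_{-k}e_ke_{-k}). \tag{1.1}$$

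We shall use several Poisson algebras of such series. Each has no zero divisors and is complete for a filtration $v$ with $v(\{F,G\})\ge v(F)+v(G)-2$. The automorphisms $e^{\operatorname{ad}\chi}$, where $\operatorname{ad}\chi=\{\chi,\cdot\}$ and $v(\chi)\ge3$, form a group by the Campbell–Hausdorff formula. We call them *Lie transformations*. To *remove* a term $R_ke_k$ means to apply the one generated by $-(R_k/g)e_k$, where $g$ is $g_k$ or its leading part.

**Lemma 1.1.** *Suppose that $g_k\ne0$ for all $k\neq0$. If $e^{\operatorname{ad}\chi}N$ depends only on the actions, so does $\chi$. Hence, if $TH=N$ for a Lie transformation $T$, then any other Lie transformation that takes $H$ to a function of the actions gives the same $N$ and the same series*
$$P_i=T^{-1}I_i.$$

**Proof.** The series $\{\chi,N\}$ has mean zero. If it is non-zero, the later terms of the exponential have higher filtration and cannot cancel it. So it vanishes, and we apply (1.1). ◇

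In $\mathbf C[[x,y]]$ the series $P_1,\dots,P_n$ are formal first integrals of $H$. We call them its *formal actions*.

In the elliptic case, put $F^*(x,y)=\bar F(y,x)$, where the bar conjugates the coefficients. Then $F$ is *real* when $F^*=F$, that is, when $F_{-k}=\bar F_k$. Generators with $\chi^*=-\chi$ preserve reality. The generator that removes a real sum of terms is of this kind.

We denote by $\operatorname{CT}$ the constant term of a Laurent polynomial. J.J. Duistermaat and W. van der Kallen [D-K] proved that if $\varphi\in\mathbf C[\zeta,\zeta^{-1}]$ and $\operatorname{CT}\varphi^m=0$ for all $m\ge1$, then $\varphi$ lies in $\zeta\mathbf C[\zeta]$ or in $\zeta^{-1}\mathbf C[\zeta^{-1}]$. Specializing parameters at a generic point gives the following form of their theorem.

**Lemma 1.2.** *Let $\varphi=\sum\varphi_j\zeta^j$ be a Laurent polynomial whose coefficients are complex rational functions of some parameters. Assume that $\varphi_j=0$ if and only if $\varphi_{-j}=0$. If $\operatorname{CT}\varphi^m=0$ for all $m\geq1$, then $\varphi=0$.*

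### b) First integrals along an axis.

In the rest of this section $n\ge2$, and $N$ is real, convergent and non-degenerate. A hat denotes the first $n-1$ components, as in $\hat z,\hat I,\hat k$. Any other axis could replace the $I_n$-axis.

**Proposition 1.3.** *There is $h_0>0$, depending only on $N$, with the following property. Let $\Sigma\subset\{|I_n|<\min(h_0,\rho^2)\}$ be a connected open neighborhood of $0$, symmetric about $\mathbf R$. Let $H=N+O(\hat z^3)$ be a real formal series in $\hat z$ with coefficients holomorphic on*
$$\{|x_n|,|y_n|<\rho,\ I_n\in\Sigma\},$$
*and with Birkhoff normal form $N$. Then the coefficient of each $\hat I^\alpha e_k$ in each formal action is a convergent series in $I_n$, which extends meromorphically to $\Sigma$ without real poles.*

**Proof.** Take $h_0$ so that on $|I_n|<h_0$ the vector $\nabla N(0,I_n)$ is bounded and its last component is bounded away from zero. For fixed $\hat k$ we then have $|g_k(0,I_n)|\ge c|k|$ on this disc, except for finitely many $k_n$.

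For real $h$ with $0<|h|<h_0$, let
$$\Lambda=\{k\in\mathbf Z^n: g_k(0,h)=0\},\qquad t=I_n-h,\qquad J=(\hat I,t).$$
For $k\in\Lambda$ let $\ell_k(J)$ be the linear part of $g_k$ at $J=0$. After decreasing $h_0$ we have, for $k\in\Lambda\setminus\{0\}$:

(i) $|\hat k|\ge4n$.

(ii) $\ell_k\neq0$, and $\ell_k,\ell_{k'}$ are proportional only if $k,k'$ are.

(iii) The order $r_k$ of $g_k(0,h+t)$ at $t=0$ is at most $n-1$.

Indeed, (i) follows from non-resonance and the preceding bound. Property (ii) holds because (ND) persists at $(0,h)$, so that the hessian of $N$ there is injective on the real span of $\Lambda$. For (iii), take a basis of the span of the $n$ functions $\partial_iN(0,I_n)$. Its Wronskian has no zero in a small punctured disc.

*Step 1: meromorphic normalization.* We normalize $H$ order by order in $\hat z$, dividing by $g_k(0,I_n)$. At each order all but finitely many divisors are bounded below on $\Sigma$, and none vanishes at $0$. So each coefficient obtained is a holomorphic function of $z_n$ divided by a holomorphic function of $I_n$ that does not vanish at $0$. By Lemma 1.1 at the origin, this procedure yields $N$ and the formal actions $P_i$. It remains to exclude a pole at a real point $h\ne0$ of $\Sigma$.

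*Step 2: localization at $h$.* Put $x_n=\xi\sqrt{h+t}$ and $y_n=\xi^{-1}\sqrt{h+t}$. For the rest of this section $e_k$ stands for $e_{\hat k}(\hat z)\xi^{k_n}$. Formulas (1.1) remain valid, and reality becomes
$$F_{-k}=(\operatorname{sign}h)^{k_n}\bar F_k. \tag{1.2}$$
Let $\mathcal O$ be the ring of functions holomorphic near $|\xi|=1$. Consider the algebras
$$\mathcal L=\mathcal O((t))[[\hat z]]\ \supset\ \mathcal L_+=\mathcal O[[t]][[\hat z]]\ \supset\ \mathcal R=\Big\{\sum_{k\in\Lambda}F_ke_k:\ F_k\in\mathbf C[[J]]\Big\},$$
filtered by the order in $\hat z$. The last inclusion holds because $k\mapsto\hat k$ is injective on $\Lambda$, by (i).

Step 1 conjugates $H$ to $N$ in $\mathcal L$. By Lemma 1.1, it suffices to conjugate $H$ to $N$ in $\mathcal L_+$.

The harmonics $k\notin\Lambda$ can be removed in $\mathcal L_+$, since for fixed $\hat k$ each Taylor coefficient of $1/g_k(0,h+t)$ is bounded in $k_n$. So we may assume that $H=N+R$ with $R\in\mathcal R$ real. By (i), $R-\langle R\rangle$ has order at least $4n$ in $\hat z$. The same is then true of $\langle R\rangle$, because the normal form in $\mathcal L$ is $N$.

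*Step 3: change of filtration.* For $0\le\sigma\le2$ let $v_\sigma$ be the monomial valuation with
$$v_\sigma(x_i)=v_\sigma(y_i)=1\ \ (i<n),\qquad v_\sigma(t)=\sigma,\qquad v_\sigma(\xi)=0.$$
Thus $v_0$ is the order in $\hat z$. We call $v_2$ the *weight*. Let $\mathcal B$ be the algebra of series of terms $F(J)e_k$, with $k\in\Lambda$, $F$ a homogeneous rational function, and weights tending to infinity.

We claim that $H$ is conjugate to $N$ in $\mathcal B$ too. The argument is modelled on Krasner's uniqueness of non-archimedean analytic continuation.

By (ii),
$$v_\sigma(g_k)=\min(r_k\sigma,2)\qquad(k\in\Lambda\setminus\{0\}). \tag{1.3}$$
Let $S$ be the ring obtained from $\mathbf C[[J]]$ by inverting these $g_k$. Let $\mathcal A$ be the completion, for $v=\inf_\sigma v_\sigma$, of the algebra of finite sums $\sum_{k\in\Lambda}F_ke_k$ with $F_k\in S$. It contains $\mathcal R$ and maps continuously to both $\mathcal L$ and $\mathcal B$.

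Division by $g_k$ lowers $v$ by at most $2$, and $v(R)\ge5$. So terms with $v\ge m\geq 5$ are removed by a generator with $v\ge m-2$, at the cost of terms with $v\ge m+1$. Hence $H$ is conjugate in $\mathcal A$ to a function of the actions $N+E$, with $v(E)\ge5$. Lemma 1.1 in $\mathcal L$ gives $v_0(E)=\infty$. We need $v_2(E)=\infty$.

Choose $E_m\in S$ with $v(E-E_m)\ge m$, for $m\geq5$. Subdivide $[0,2]$ at the finitely many points $2/r_k$, and let $[a,b]$ be one of the resulting intervals. The valuation of a non-zero element of $\mathbf C[[J]]$ is the minimum of finitely many affine functions of $\sigma$. By (1.3), $\sigma\mapsto v_\sigma(E_m)$ is therefore continuous and concave on $[a,b]$, unless $E_m=0$. It is also non-negative.

Suppose $v_a(E)=\infty$. Then $v_a(E_m)\ge m$, and concavity gives $v_\sigma(E_m)\ge m(b-\sigma)/(b-a)$. Thus $v_\sigma(E)=\infty$ for $a\le\sigma<b$. It follows that $v_\sigma(E_m)\ge m$ for these $\sigma$, and by continuity for $\sigma=b$. So $v_b(E)=\infty$. After finitely many intervals the claim is proved.

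*Step 4: conclusion.* Let $R^d$ be the part of $R$ of lowest weight $d\geq4n$. By Lemma 1.4 below, it has mean zero and
$$\chi=-\sum_{k\neq0}(R^d_k/\ell_k)e_k$$
belongs to $\mathcal R$. This generator has weight $d-2$ and order at least $4n$ in $\hat z$. It removes $R^d$ and leaves a real remainder in $\mathcal R$ of weight greater than $d$. We repeat this step. The product of the transformations converges in $\mathcal R$ for the weight, and conjugates $H$ to $N$ in $\mathcal L_+$. ◇

### c) A single resonance.

**Lemma 1.4.** *Let $R\in\mathcal R$ be real, with lowest part $R^d$ of weight $d\ge4n$. If $N+R$ is conjugate to $N$ by a Lie transformation of $\mathcal B$, then $\langle R^d\rangle=0$ and $\ell_k$ divides $R^d_k$ for every $k\in\Lambda\setminus\{0\}$.*

**Proof.** In $\mathcal B$ all non-zero harmonics can be removed weight by weight, dividing by the $\ell_k$. This leaves $\langle R^d\rangle$ unchanged, so it vanishes by Lemma 1.1.

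Fix a primitive $k\in\Lambda$, and write
$$D=D_k,\qquad g=g_k,\qquad \ell=\ell_k,\qquad M=e_ke_{-k}=\prod_{i<n}I_i^{|k_i|}.$$
Complete $\ell$ to real linear coordinates $(\ell,u)$ on the space of $J$, and let $\mathbf K=\mathbf C(u)$.

*Reduction.* Weight by weight, we remove all harmonics outside $\mathbf Zk$. From each term $Fe_{jk}$ with $j\ne0$ we also remove $(F-F|_{\ell=0})e_{jk}$. By (ii), these operations never create a pole along $\ell=0$. We obtain a real hamiltonian $N+W$, where
$$W=W_0+\sum_{j\ne0}W_je_{jk}.$$
Here $W_0$ has no pole along $\ell=0$, and the other $W_j$ depend only on $u$. The series $W$ has weight at least $d$, and its part of weight $d$ is
$$f=\sum_{j\ne0}f_je_{jk},\qquad f_j=R^d_{jk}\big|_{\ell=0}.$$
We must show that $f=0$.

*An identity.* We claim that
$$\sum_{m\ge1}\frac{(-1)^m}{m!}\,(g^{-1}D)^{m-1}\big(g^{-1}\langle W^m\rangle\big)=0. \tag{1.4}$$
This is a form of Lagrange inversion. For one degree of freedom and constant $g$, the invariance of the left side is proved by D. Treschev [Tr] with the same telescoping argument.

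By completing the normalization and using Lemma 1.1, we can write $N+W=e^{\operatorname{ad}\chi}N$, where $\chi$ has harmonics in $\mathbf Zk$ and weight at least $3$. Define $W(\tau)$ by $N+W(\tau)=e^{\tau\operatorname{ad}\chi}N$. It has weight at least $5$, so the series (1.4) formed with $W(\tau)$ converges in $\mathcal B$. Put $\chi'=\sum j\chi_{jk}e_{jk}$. By (1.1),
$$\partial_\tau W=g\chi'+\{\chi,W\},\qquad \partial_\tau\langle W^m\rangle=mg\langle\chi'W^{m-1}\rangle+D\langle\chi'W^m\rangle.$$
So the derivative of the $m$-th term of (1.4) is $T_m-T_{m-1}$, where
$$T_m=\frac{(-1)^m}{m!}(g^{-1}D)^m\langle\chi'W^m\rangle.$$
Since $T_0=0$ and $T_m\to0$, the sum does not depend on $\tau$. It vanishes at $\tau=0$, which proves (1.4).

*Rescaling.* We multiply the part of weight $w$ of $g$ by $\varepsilon^{w-2}$, and that of $W$ by $\varepsilon^{w-4}$. We call the first series $G$, and keep the name $W$ for the second. With $a=d-4$,
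$$G=\ell+O(\varepsilon),\qquad W=\varepsilon^af+O(\varepsilon^{a+1}),$$
and (1.4) holds with $G$ in place of $g$.

We take $G$ as a formal coordinate instead of $\ell$. Then $M,W_0,DG\in\mathbf K[[G,\varepsilon]]$, and (1.4) is an identity in $\mathbf K((G))[[\varepsilon]]$. In these coordinates
$$D=D_0+(DG)\,\partial_G,\qquad D_0=\sum (Du_i)\,\partial_{u_i},\qquad DG=D\ell+O(\varepsilon),$$
where $D\ell$ and the $Du_i$ are constants. We now give $\varepsilon$ degree $1$ and $G$ a suitable degree $\gamma>0$, and extract the part of lowest degree of (1.4).

*Case A: $M$ does not vanish identically on $\ell=0$.* Let $s$ be the minimum of $a$ and the order in $\varepsilon$ of $DG|_{G=0}$. Let $b\in\mathbf K$ be the coefficient of $\varepsilon^s$ in that series, so that $b\ne0$ if $s<a$. Take $\gamma=(a+s)/2$. We have
$$\varepsilon^aG^{-1}D=\varepsilon^aG^{-1}D_0+\varepsilon^{a+s}(b+O(\varepsilon))G^{-1}\partial_G+O(\varepsilon^{a+1})\,\partial_G,$$
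where the $O$-terms lie in $\mathbf K[[G,\varepsilon]]$. This operator does not lower the degree. Its part of degree zero, at $\varepsilon=1$, is
$$\mathcal E=bG^{-1}\partial_G\ \text{ if }s<a,\qquad \mathcal E=G^{-1}(D_0+b\,\partial_G)\ \text{ if }s=a.$$
So the part of degree $a-\gamma$ of (1.4) gives
$$\sum_{m\ge1}\frac{(-1)^m}{m!}\,\mathcal E^{m-1}(G^{-1}c_m)=0,\qquad c_m=\langle f^m\rangle\big|_{\ell=0}. \tag{1.5}$$

If $s<a$, the $m$-th term is a non-zero constant times $b^{m-1}c_mG^{1-2m}$. Hence all the $c_m$ vanish.

If $s=a$, then $D\ell=0$, and $D_0$ is the derivative in the direction $k$ inside the hyperplane $\ell=0$. Suppose that $m$ is the least index with $c_m\ne0$. The coefficient of $G^{-m}$ in (1.5) gives $D_0^{m-1}c_m=0$. But $f$ has mean zero, so the polynomial $c_m$ is divisible by $M^{\lceil m/2\rceil}$. On a generic line of direction $k$ in the hyperplane, its degree is then at least $|\hat k|m/2>m-1$. This is a contradiction, so again all the $c_m$ vanish.

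Now $c_m=\operatorname{CT}\varphi^m$ for
$$\varphi=\sum_{j>0}\big(f_j\zeta^j+f_{-j}(M|_{\ell=0})^j\zeta^{-j}\big).$$
By (1.2) and Lemma 1.2, $f=0$.

*Case B: $\ell$ is a multiple of some $I_i$ with $i<n$ and $k_i\ne0$.* Then $D\ell\ne0$. By (iii), $G|_{\ell=0}$ has order $p\le2n-4$ in $\varepsilon$, and hence so does $I_i|_{G=0}$. For any $\gamma>p$, the part of lowest degree of $M$ is therefore $\varepsilon^qM_0$, with $q=p|k_i|$ and $M_0\in\mathbf K\setminus\{0\}$.

Suppose that $f\ne0$. Let $o_0,o_1$ be the orders in $\varepsilon$ of the coefficients of $G^0,G^1$ in $W_0$. Take
$$\gamma=\min\Big(\frac{o_0}2,\ o_1,\ \frac12\min_{j\ne0}\big(\operatorname{ord}_\varepsilon W_j+|j|q/2\big)\Big).$$
This number is finite, and $\gamma\ge a/2\ge2n-2>p$.

By the choice of $\gamma$, $\langle W^m\rangle$ has degree at least $2m\gamma$. Its part of that degree, at $\varepsilon=1$, is $\operatorname{CT}(\beta G+\varphi)^m$, where
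$$\varphi=w_0+\sum_{j>0}\big(w_j\zeta^j+w_{-j}M_0^j\zeta^{-j}\big).$$
Here $w_0+\beta G$ is the part of degree $2\gamma$ of $W_0$. For $j\neq0$, $w_j$ is the leading coefficient of $W_j$ if $\operatorname{ord}_\varepsilon W_j+|j|q/2=2\gamma$, and is zero otherwise. At least one of $\beta,\varphi$ is non-zero.

The part of degree $\gamma$ of (1.4) gives
$$\sum_{m\ge1}\frac{(-1)^m}{m!}\big((D\ell)\,G^{-1}\partial_G\big)^{m-1}\big(G^{-1}\operatorname{CT}(\beta G+\varphi)^m\big)=0.$$
The $m$-th term contains no power of $G$ above $G^{1-m}$, so the coefficient of $G^0$ gives $\beta=0$. The $m$-th term is then a non-zero constant times $G^{1-2m}\operatorname{CT}\varphi^m$. By (1.2) and Lemma 1.2, $\varphi=0$, a contradiction. ◇

## 2) Proof of the theorems.

### a) Potential theory.

The first lemma is the argument of [PM]. We write $N=\sum N_\alpha I^\alpha$.

**Lemma 2.1.** *Let $V$ be a finite dimensional complex affine space of hamiltonians with quadratic part $H_2$. If the normal form converges on a non-pluripolar subset of $V$, then on each compact $K\subset V$ there is a bound $|N_\alpha|\le C^{|\alpha|}$.*

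**Proof.** The coefficient $N_\alpha$ is a polynomial on $V$ of degree at most $2|\alpha|-2$ ([PM], Proposition 1.1). A countable union of pluripolar sets is pluripolar. So for some integer $m$ the compact set
$$E=\{H\in V:\ \|H\|\le m,\ |N_\alpha|\le m^{|\alpha|}\text{ for all }\alpha\}$$
is not pluripolar. We conclude by the Bernstein–Walsh inequality ([Kl], ch. 5): there is $C$ such that $\sup_K|P|\le C^{\deg P}\sup_E|P|$ for all polynomials $P$. ◇

The second lemma replaces all small divisor estimates. It bounds a quotient that is only known to exist up to a finite order. For $I\in\mathbf C^j$, with the euclidean norm, put
$$\Delta(r,\kappa)=\{(I,\tau)\in\mathbf C^j\times\mathbf C:\ |\tau|<\kappa(r^2-\|I\|^2)\}.$$

**Lemma 2.2.** *Given $c,C_0>0$, there are $\kappa_*\in(0,1)$ and $C$ with the following property. Let $0<\delta<r\le1$ and $0<\kappa\le\kappa_*$. Let $g$ be holomorphic on $\{\|I\|<2r,\ |\tau|<2r\}$, with first derivatives bounded by $C_0$. Assume that $|g|\ge c$ everywhere, or that $\operatorname{Re}\partial g/\partial I_i\ge c$ everywhere for some $i$.*

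*Let $f$ be holomorphic with $|f|\le1$ on $\Delta(r,\kappa)$, and suppose that*
$$f=g\sum_{a<s}q_a(I)\tau^a+O(\tau^s),$$
*with $q_a$ holomorphic on $\|I\|<r$. Then*
$$|q_a(I)\tau^a|\le C\delta^{-2}\quad\text{on }\Delta(r-\delta,\kappa),\quad\text{for }a+1\le 9s/10 .$$

**Proof.** If $|g|\ge c$, we apply Cauchy's inequality to $f/g$. Otherwise we write $w=I_i$ and freeze the other actions. Then $|g(w,\tau)-g(w',\tau)|\ge c|w-w'|$. So, for fixed $\tau$, on any closed disc in the variable $w$,
$$|g(w,\tau)|\ge\tfrac c2|w-w_*|, \tag{2.1}$$
where $w_*$ is a point of the disc that minimizes $|g|$. Moreover $\tau$ is an injective coordinate on the curve $Z=\{g=0\}\cap\Delta(r,\kappa)$, and $|dw/d\tau|\le C_1=C_0/c$ there.

Put $d=r^2-\|I\|^2$ and $t=|\tau|/(\kappa d)$. We first show that
$$|f|\le t^{9s/10}\quad\text{on }Z. \tag{2.2}$$
On $Z\setminus\{\tau=0\}$ we have, if $\kappa C_1\le1/4$,
$$0\le\partial\bar\partial\log t\le\frac{C_1^2}{d^2},\qquad|\partial\log t|\ge\frac1{2|\tau|}-\frac{C_1}d\ge\frac1{4|\tau|}.$$
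So for small $\kappa_*$ the function $\psi=\log t+(1-t)/10$ is superharmonic:
$$\partial\bar\partial\psi=\Big(1-\frac t{10}\Big)\partial\bar\partial\log t-\frac t{10}|\partial\log t|^2\le\frac1{d^2}\Big(C_1^2-\frac1{160\kappa^2}\Big)\le0.$$
Thus $s^{-1}\log|f|-\psi$ is subharmonic. It is bounded above near $\tau=0$, since $f|_Z=O(\tau^s)$.

The curve $Z$ cannot accumulate at a point where $d=\tau=0$. Near such a point we would have $d\le2C_1|\tau|$ on $Z$, contrary to $|\tau|<\kappa d$. Hence $t\to1$ at the boundary of $Z$, and the maximum principle gives $\log|f|\le s\psi$. Since $\psi\le\frac9{10}\log t$, this proves (2.2).

Now fix $I^0$ with $\|I^0\|<r-\delta$. Let $T=\kappa((r-\delta)^2-\|I^0\|^2)$, and let $E$ be the closed disc of radius $\delta/2$ about $I^0_i$. Then $E\times\{|\tau|\le T\}\subset\Delta(r,\kappa)$. For almost every $w\in E$, the zeros $\tau_p$ of $g(w,\cdot)$ in $|\tau|\le T$ are simple and satisfy $0<|\tau_p|<T$. We apply the residue theorem to $f/(g\tau^{a+1})$. By (2.2), $|f(w,\tau_p)|\le(|\tau_p|/T)^{a+1}$, so
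$$|q_a(w)|T^a\le\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{|g(w,Te^{i\theta})|}+\frac1T\sum_p\frac1{|g_\tau(w,\tau_p)|}.$$

We integrate over $E$ with respect to area. By (2.1) the first term contributes $O(\delta)$. In the second we change variables from $w$ to $\tau$ on $Z$, with jacobian $|g_\tau/g_w|^2$. It contributes at most $\pi TC_0/c^2$. The mean value inequality for $q_a$ on $E$ finishes the proof. ◇

### b) Proof of theorem 1.

By Lemma 2.1 it is enough to find one complex cubic form in the $x_i+y_i$ that gives a divergent normal form. The real case follows, because a pluripolar subset of $\mathbf C^m$ meets $\mathbf R^m$ in a set of measure zero.

The $\lambda_i$ are linearly dependent over $\mathbf R$. We keep a minimal dependent subfamily and leave the other degrees of freedom linear. So we may assume that $n\in\{2,3\}$ and
$$\lambda_n=\sum_{i<n}t_i\lambda_i,\qquad t_i\in\mathbf R\setminus\{0\}.$$

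**The cubic oscillator.** For the hamiltonian $xy+q^3$, where $q=x+y$, we have $\dot q=x-y$ and $\ddot q=q+6q^2$. Put
$$\wp(a,b)=\frac1{12}+\sum_{m\ge1}\frac{m\,(a^m+b^m-2(ab)^m)}{1-(ab)^m}.$$
This is the Fourier expansion of the Weierstrass function ([Sil], ch. I). It satisfies
$$(a\partial_a-b\partial_b)^2\wp=6\wp^2-E_4(ab)/24,$$
where $E_4(s)=1+240s+\cdots$ is the Eisenstein series.

Let $\omega=E_4(ab)^{-1/4}$. Along the flow $\dot a=\omega a$, $\dot b=-\omega b$, the function $q=\omega^2\wp-1/12$ solves $\ddot q=q+6q^2$. This gives a conjugacy $(a,b)\mapsto(x,y)$, tangent to the identity. Both flows preserve area, so the jacobian is a first integral, hence a function $s(ab)$. With $I=\int_0^{ab}s$, the coordinates $(a,b)\sqrt{I/ab}$ are symplectic, and they normalize the oscillator.

In these coordinates the frequency is $\omega(I)=1-60I+\cdots$, and for $m\ne0$ the harmonics of $q$ and $q^2$ are
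$$[q]_m=\frac{\omega^2|m|\,(ab/I)^{|m|/2}}{1-(ab)^{|m|}},\qquad[q^2]_m=\frac{m^2\omega^2-1}6\,[q]_m.$$
There is a fixed disc about $I=0$ on which none of them with $|m|\ge2$ vanishes.

**The coupling.** With $q_i=x_i+y_i$, consider
$$H_\mu=\sum_i\lambda_i(x_iy_i+q_i^3)+\mu F,\qquad F=q_1^2q_2\ \ (n=2),\qquad F=q_1q_2q_3\ \ (n=3).$$
We normalize each oscillator. The divisors of the uncoupled system are $g_k=\sum k_i\lambda_i\omega(I_i)$. On a fixed polydisc $|I_i|<\rho^2$ we have $|F_k|\le C\rho^{-|k|}$, and $F_k$ has no zero there if all $|k_i|\ge2$. By (1.1), the coefficient of $\mu^2$ in the normal form of $H_\mu$ is
$$K=-\frac12\sum_{k\ne0}D_k\Big(\frac{F_kF_{-k}\,e_ke_{-k}}{g_k}\Big).$$
If the normal form of $H_\mu$ converged for every $\mu\in\mathbf C$, then $K$ would converge, by Lemma 2.1 and Cauchy's inequality. We show that it does not.

Expand $K$ in powers of $\hat I$. Each coefficient involves finitely many $\hat k$. For these, $|g_k(0,I_n)|\ge c|k|$ on $|I_n|<\rho^2$ with finitely many exceptions, if $\rho$ is small. So the series for each coefficient converges to a meromorphic function on that disc. It suffices to find poles of these functions arbitrarily close to $0$.

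Choose a sequence of primitive vectors $k$ with $-k_i/k_n\to t_i$ for $i<n$. By non-resonance the $t_i$ are not all rational, so all the $|k_i|$ tend to infinity. Since $\omega'(0)\ne0$, the equation $g_k(0,h)=0$ has a solution $h\neq0$, which tends to $0$ along the sequence.

If also $g_{k'}(0,h)=0$, then $k_nk'-k'_nk$ has last component zero and is orthogonal to $\lambda$. Hence $k'\in\mathbf Zk$, and only multiples of $k$ can produce a pole at $h$. Among them, only $\pm k$ contribute in degree $|\hat k|-1$ in $\hat I$. Their contribution is
$$-\Big(\sum_{i<n}k_i\,\partial_{I_i}\prod_{l<n}I_l^{|k_l|}\Big)\frac{I_n^{|k_n|}\,(F_kF_{-k})(0,I_n)}{g_k(0,I_n)},$$
which has a pole at $h$. So $K$ diverges. ◇

### c) Proof of theorem 2.

**Order of the variables.** Condition (ND) says that the matrix $(A\,|\,\lambda)$ has rank $n$. We complete $\lambda$ to a basis with $n-1$ columns of $A$, and renumber the variables so that these come first. Deleting the last row, we see that the analogous matrix for the first $n-1$ variables has rank $n-1$. Repeating this, we obtain for each $0\le j<n$:
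$$v\in\mathbf R^{j+1}\times\{0\},\quad v\cdot\lambda=0,\quad(Av)_1=\dots=(Av)_j=0\quad\Longrightarrow\quad v=0. \tag{2.3}$$
Fix $j$ and write
$$z^\circ=(z_1,\dots,z_j),\qquad z'=(z_{j+1},\dots,z_n),\qquad z''=(z_{j+2},\dots,z_n),$$
with the same notation for $I$ and $k$.

**Proposition 2.3.** *Let $H=N+O(z'^3)$ be real analytic, with Birkhoff normal form $N$. There is a real analytic symplectic germ $\Phi$, tangent to the identity, with $H\circ\Phi=N+O(z''^3)$.*

The hypothesis holds for $j=0$, and the conclusion for $j=n-1$ means $H\circ\Phi=N$. So Theorem 2 follows by induction on $j$. We now prove the proposition.

**Geometry of the resonances.** Call $k$ *admissible* if $k\ne0$ and $|k''|\le2$. The closure of the set of admissible directions $k/|k|$ is compact, and its accumulation points lie in $\mathbf R^{j+1}\times\{0\}$. By non-resonance and (2.3), the linear forms $v\cdot\lambda,(Av)_1,\dots,(Av)_j$ have no common zero on it. Hence there are $c>0$ and a ball about $0$ in $\mathbf C^n$ such that, for each admissible $k$, one of the inequalities
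$$|g_k|\ge c|k|,\qquad\pm\operatorname{Re}\,\partial g_k/\partial I_i\ge c|k|\quad(i\le j) \tag{2.4}$$
holds throughout the ball. In particular the sets $Z_k=\{I^\circ:g_k(I^\circ,0)=0\}$ are smooth in this ball.

**Lemma 2.4.** *There are arbitrarily small star-shaped neighborhoods $\Omega$ of $0$ in $\mathbf C^j$, invariant under conjugation, such that for each admissible $k$ every connected component of $Z_k\cap\Omega$ contains a real point of a coordinate axis.*

**Proof.** By (2.4) there is $C_1$, independent of $k$, with the following property. If $w$ is tangent to $Z_k$ at a point $I$ near $0$, then $I+sw$ lies within $C_1s^2\|w\|^2$ of $Z_k$ for small real $s$. Fix $B>(j+1)C_1$. On $\|I\|<1/(4B)$ put
$$\Psi(I)=\sum_{i\le j}\big(|\operatorname{Re}I_i|-B(\operatorname{Re}I_i)^2\big)+\|\operatorname{Im}I\|.$$
This function is $(j+1)$-Lipschitz, comparable to $\|I\|$, and increasing along rays. Let $\Omega=\{\Psi<\eta\}$ with $\eta$ small. On a component of $Z_k\cap\Omega$, $\Psi$ attains its minimum at some point $I$.

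Suppose that $\operatorname{Im}I\ne0$. The divisor vanishes at both $I$ and $\bar I$. By Taylor's formula and (2.4), there is a tangent vector $w=-i\operatorname{Im}I+O(\|\operatorname{Im}I\|^2)$ at $I$. For small $\eta$, $\Psi$ decreases to first order in the direction $w$, which contradicts minimality. So $I$ is real.

Suppose that two coordinates of $I$ are non-zero. There is a real unit tangent vector $w$ supported on these two coordinates, and
$$\Psi(I+sw)+\Psi(I-sw)=2\Psi(I)-2Bs^2.$$
Moving both points back to $Z_k$ adds at most $2(j+1)C_1s^2$. This again contradicts minimality. ◇

**Normalization over a fixed base.** Let $H$ be holomorphic on the polydisc of radius $2\rho$. Take $\Omega\subset\{\|I^\circ\|<\rho^2/4\}$ as in Lemma 2.4, small enough for Proposition 1.3 to apply on each axis. Put
$$\mathcal D=\{z^\circ:\ |x_i|,|y_i|<\rho\ (i\le j),\ I^\circ\in\Omega\}.$$
For $j=0$ this is a point.

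We work with formal series in $z'$ whose coefficients are holomorphic on $\mathcal D$, or on a smaller base of the same form. Let $O(m)$ be the space of those of order at least $m$ in $z'$. Inside $O(3)$ we define:

- $\mathfrak a$, the series of order at least $3$ in $z''$;
- $\mathfrak h$, the sum of $\mathfrak a$ and the functions of the actions;
- $\mathfrak m$, the series of mean zero and degree at most $2$ in $z''$.

Then $O(3)=\mathfrak h\oplus\mathfrak m$, and all harmonics in $\mathfrak m$ are admissible. Both $\mathfrak a$ and $\mathfrak h$ are Lie algebras, stable under brackets with functions of the actions. We say that $H$ is *normalizable* over a base if some Lie transformation over that base takes $H$ into $N+\mathfrak h$.

**Lemma 2.5.** *$H$ is normalizable over $\mathcal D$.*

**Proof.** Suppose that $H$ has been transformed over $\mathcal D$ into a real series $\tilde H\in N+\mathfrak h+O(m)$, with $m\geq3$. Let $R$ be the part of order $m$ of the $\mathfrak m$-component of $\tilde H-N$. It is removed by
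$$\chi=-\sum_k\frac{R_k}{g_k(I^\circ,0)}\,e_k.$$
A priori this is only a formal series at the origin. It suffices to show that its coefficients are holomorphic on $\mathcal D$.

The hamiltonian $e^{\operatorname{ad}\chi}\tilde H$ depends only on the actions modulo $\mathfrak b=\mathfrak a+O(m+1)$. So its Birkhoff normalization can be carried out with generators in the Lie algebra $\mathfrak b$. Hence the formal actions of $\tilde H$ satisfy
$$P_l\equiv I_l+\sum_kk_l\,\frac{R_k}{g_k(I^\circ,0)}\,e_k\pmod{\mathfrak b}. \tag{2.5}$$

For each $i\le j$, the difference $\tilde H-N$ has order at least $3$ in the variables other than $z_i$. So Proposition 1.3 applies along the $I_i$-axis. Choose $l$ with $k_l\ne0$ in (2.5). We find that the Taylor coefficients of $R_k/g_k(I^\circ,0)$ transverse to this axis have no real poles in $\Omega$.

Now $R_k$ is a polynomial in $I'$ with coefficients holomorphic on $\Omega$. At each real point of $Z_k\cap\Omega$ on an axis, these coefficients are thus formally divisible by $g_k(I^\circ,0)$. So they vanish on $Z_k$ near that point. By Lemma 2.4 they vanish on all of $Z_k\cap\Omega$. By (2.4) the quotients are holomorphic on $\Omega$.

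Finally, for each $\rho'<\rho$, Cauchy's inequality bounds the coefficients of $R_k$ by $C\rho'^{-|k|}$ on compact subsets of $\Omega$. The quotients satisfy bounds of the same form. This is clear in the first case of (2.4). In the second, use (2.1) on a disc of fixed small radius $\eta$ in the variable $I_i$. One of the concentric circles of radii $\eta/2$ and $\eta$ is at distance at least $\eta/4$ from $w_*$, and we apply the maximum principle on it. So the series for $\chi$ converges on $\mathcal D$. ◇

**Lemma 2.6.** *Let $\tilde H\in N+\mathfrak a+O(m)$, $m\geq3$, be real and normalizable over some base, with Birkhoff normal form $N$. Then there is $\chi\in\mathfrak m\cap O(m)$ over that base, with $\chi^*=-\chi$, such that $e^{\operatorname{ad}\chi}\tilde H\in N+\mathfrak a$.*

**Proof.** By the Campbell–Hausdorff formula, applied order by order, every Lie transformation factors as $e^{\operatorname{ad}Y}e^{\operatorname{ad}\chi}$ with $Y\in\mathfrak h$ and $\chi\in\mathfrak m$. (The same device is used in [L-S].) The first factor preserves $N+\mathfrak h$. So $e^{\operatorname{ad}\chi}\tilde H\in N+\mathfrak h$ for some $\chi\in\mathfrak m$.

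If we change $\chi$ by an element of $\mathfrak m$ with lowest part $X$, of order $p$, then $e^{\operatorname{ad}\chi}\tilde H$ changes at order $p$ by the non-zero element $\sum g_k(I^\circ,0)X_ke_k$ of $\mathfrak m$. Hence $\chi$ is unique, and therefore $\chi^*=-\chi$. Comparison with the generator $0$ shows that $\chi\in O(m)$.

Finally, a hamiltonian in $N+u(I)+\mathfrak a$ is normalized at the origin by generators in $\mathfrak a$. Its Birkhoff normal form is then $N+u$ modulo $\mathfrak a$. In our case this forces $u\in\mathfrak a$. ◇

**The Newton scheme.** Let $|z'|$ be the maximum norm, and put
$$U(r,\kappa)=\{z:\ |x_i|,|y_i|<2\sqrt r\ \ (i\le j),\quad|z'|<\kappa(r^2-\|I^\circ\|^2)\}.$$
Fix $r_0$ so small that the base of $U(r_0,\kappa)$ is relatively compact in $\mathcal D$, and that (2.4) holds wherever it is used below. We take $r_0/2\le r\le r_0$ and $\kappa\le\kappa_*$. The constants below do not depend on $r,\kappa,\delta,m,s$. The distance from $U(r-\delta,\kappa)$ to the complement of $U(r,\kappa)$ is at least $c\kappa\delta$.

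Define $L\chi=\sum g_k(I^\circ,I_{j+1},0)\chi_ke_k$. Let $\chi_{<s}$ be the sum of the terms of $\chi$ of order less than $s$ in $z'$. Suppose that $\chi\in\mathfrak m$ is defined over the base of $U(r,\kappa)$, and that $L\chi\equiv F$ modulo $O(s)$, with $F$ holomorphic on $U(r,\kappa)$. We claim that
$$\sup_{U(r-\delta,\kappa)}|\chi_{<\lfloor9s/10\rfloor}|\le(s/\delta)^C\sup_{U(r,\kappa)}|F|. \tag{2.6}$$

To see this, let $\sup|F|=1$. The $k$-th harmonic of $F$ has the form $e_{k^\circ}(z^\circ)f_k(I^\circ,z')$, and Cauchy's inequality gives $|f_k|\le(2\sqrt r)^{-|k^\circ|}$. We restrict to a line $z'=\tau\zeta$ with $|\zeta|=1$, and apply Lemma 2.2 with
$$g=\pm|k|^{-1}g_k(I^\circ,\tau^2I_{j+1}(\zeta),0).$$
On $U(r-\delta,\kappa)$, each part of $\chi_ke_k$ of order less than $\lfloor 9s/10\rfloor$ is then bounded by $C\delta^{-2}(1-\delta/r)^{|k^\circ|/2}$. Summing over the orders, over $|k'|<s$ and over $k^\circ\in\mathbf Z^j$ gives (2.6).

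We now describe one step of the iteration. Let $m\ge100$. Assume that $H\in N+\mathfrak a+O(m)$ is real, holomorphic and bounded by a fixed constant on $U(r,\kappa)$, and normalizable over its base. Put $\delta=r_0/m$ and $m_+=\lceil3m/2\rceil$.

Take $\chi$ from Lemma 2.6. Then
$$H-N+\{\chi,H\}\in\mathfrak a+O(2m-2).$$
Let $F^{[p]}$ denote the part of $F$ of degree $p$ in $z''$. The bracket of $\chi$ with the $O(m)$ part of $H$ lies in $O(2m-2)$. Also $\{\chi^{[0]}+\chi^{[2]},\mathfrak a\}\subset\mathfrak a$, while $\{\chi^{[1]},\mathfrak a\}$ has order at least $2$ in $z''$. So, modulo $O(2m-2)$,
$$L\chi^{[p]}\equiv-(H-N)^{[p]}\quad(p=0,1),\qquad L\chi^{[2]}\equiv-\big(H-N+\{\chi^{[0]}+\chi^{[1]},H\}\big)^{[2]}.$$

We apply (2.6) to the first two congruences. This bounds the truncations of $\chi^{[0]}$ and $\chi^{[1]}$ below the order $s=\lfloor9(2m-2)/10\rfloor$. With these truncations inserted, the third congruence still holds modulo $O(s)$. We bound its right side by Cauchy's inequalities and apply (2.6) again. Since $\lfloor9s/10\rfloor\ge m_+$, the function $X=\chi_{<m_+}$ satisfies
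$$|X|\le(m/\kappa)^C\quad\text{on }U(r-3\delta,\kappa).$$

Put $\kappa_+=\kappa(\kappa/m)^{C'/m}$, where $C'$ is a large constant. Since $X\in O(m)$, the Schwarz lemma in $z'$ gives
$$|X|\le(\kappa_+/\kappa)^m(m/\kappa)^C\le(\kappa_+/\kappa)^2(\kappa/m)^{C'/2-C}\quad\text{on }U(r-3\delta,\kappa_+).$$
For large $C'$ this is an arbitrarily small fixed multiple of $(\kappa_+\delta)^2$. By Cauchy's inequalities, the time one map $\phi$ of the vector field $\{X,\cdot\}$ sends $U(r-5\delta,\kappa_+)$ into $U(r-4\delta,\kappa_+)$.

The new hamiltonian $H\circ\phi=e^{\operatorname{ad}X}H$ is real and has the same bound as $H$. It is normalizable over the smaller base, because Lie transformations form a group. It agrees with $e^{\operatorname{ad}\chi}H$ modulo $O(m_+)$, so it lies in $N+\mathfrak a+O(m_+)$. The step can therefore be repeated.

To start, we use Lemmas 2.5 and 2.6 and apply the time one map of $\chi_{<100}$. It is defined on $U(r_0,\kappa_0)$ for small $\kappa_0$, and it gives the hypotheses of the step with $m_0=100$.

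Then $m_\nu\ge100(3/2)^\nu$, so $\sum5\delta_\nu<r_0/2$. Moreover
$$\log\frac1{\kappa_{\nu+1}}=\Big(1+\frac{C'}{m_\nu}\Big)\log\frac1{\kappa_\nu}+\frac{C'\log m_\nu}{m_\nu},$$
so $\kappa_\nu$ decreases to a limit $\kappa_\infty>0$. The successive compositions of the time one maps are thus defined and uniformly bounded on $U(r_0/2,\kappa_\infty)$. Each of their Taylor coefficients at $0$ is eventually constant. By Montel's theorem they converge to a real symplectic map $\Phi$, tangent to the identity, with $H\circ\Phi\in N+\mathfrak a$. This proves Proposition 2.3 and Theorem 2. ◇

**Remark.** Ellipticity cannot be dropped from Theorem 2. Take real variables $x,y$, a real non-resonant $\lambda\in\mathbf R^2$, and $N=\lambda\cdot I+I_2^2/2$, which satisfies (ND). Choose vectors $k^m$ with $0<k^1_1<k^2_1<\cdots$ such that $h_m=-k^m\cdot\lambda/k^m_2\to0$. Let $H=N+\sum\varepsilon_me_{k^m}$.

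The normalization involves only harmonics with $k_1>0$, so the normal form is $N$. The harmonic $k=k^m$ of the equation $\{P_1,H\}=0$ reads
$$g_k\,(P_1)_k=k_1\varepsilon_m+S_m(I),$$
where $S_m$ depends only on $\varepsilon_1,\dots,\varepsilon_{m-1}$. Choose the real numbers $\varepsilon_m$ successively, so small that $H$ is entire, and so that the right side is non-zero at $(0,h_m)$ whenever it converges there. Since $g_k(0,h_m)=0$, the series $P_1$ diverges. Hence no normalization converges.
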